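\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage[british]{babel}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{defn}{Definition}[section]
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{fact}[defn]{Fact}
\newtheorem{cor}[defn]{Corollary}

\title{Irrational Stable Commutator Length\\ in Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We obtain two results on stable commutator length (scl):
\begin{itemize}
\item On hyperbolic groups, scl need not be rational, or even algebraic.
  Every positive real number computable in polynomial time and linear space,
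  for instance $\sqrt2$ or $\pi$, is the scl of an element of a torsion-free
  hyperbolic group. For numbers at least $2$, the group can be given by a
  $C'(1/6)$ presentation.
\item No algorithm decides whether the scl of a generator of a $C'(1/6)$
  presentation is rational, or whether it equals a given rational number.
\end{itemize}
The relators of our groups are Wang tiles that compute affine maps.
\end{abstract}

The stable commutator length of a group element $g$ counts how many
commutators are needed, per copy of $g$, to write large powers of $g$.
Topologists see in it the least complexity of a surface bounding a loop, and
by a theorem of Bavard \cite{Bavard} it is dual to quasimorphisms. The
standard reference is \cite{CalBook}.

We are concerned here with the real numbers that arise in this way. The
question of their arithmetic nature, for finitely presented groups, goes back
to Gromov \cite[6.C]{Gromov}.

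Calegari \cite{CalFree} proved that scl is rational on free groups, and Chen
\cite{Chen} extended this to many graphs of groups. In the other direction,
Zhuang \cite{Zhuang} found transcendental values in finitely presented groups,
namely central extensions of groups of piecewise affine maps of the circle.
Fournier-Facio and Lodha \cite{FFL} found algebraic irrational values in
finitely presented simple groups. Heuer \cite{Heuer} showed that the values on
recursively presented groups are exactly the nonnegative right-computable
numbers.

The finitely presented examples above are not hyperbolic. For hyperbolic
groups much is known about the small values of scl \cite{CalFuj}, but it has
remained open, to our knowledge, whether all values are rational. The answer
is negative, in a strong form:

\begin{theorem*}
Let $\rho>0$ be a real number computable in polynomial time and linear space.
There is a torsion-free hyperbolic group, with a finite aspherical
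presentation, in which a generator $g$ satisfies $\scl(g)=\rho$.

If $\rho\geq 2$, the presentation can be taken to be $C'(1/6)$.
\end{theorem*}

\paragraph{}
The starting point is the method by which Jeandel \cite{Jeandel} builds
aperiodic subshifts on groups, itself based on a construction of Kari
\cite{Kari96,Kari07}. A real number is stored as the average of a row of
digits, a row of Wang tiles applies a rational affine map to this average, and
a stack of rows follows an orbit of a piecewise affine system. In
\cite{Jeandel} the group is given, and the tiles are laid on it. Here the
tiles become the relators of a new group, and what they tile is the surfaces
bounding the powers of $g$.

Such a surface does not have to obey the rules: it may break them anywhere,
and pay for this in genus. Kari's tiles suit this situation because they are
correct for a linear reason. Summing one identity over all the tiles shows
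that $\Delta$ defects change the total of the stored digits by only
$O(\Delta)$. We arrange that such a change saves less genus than the defects
cost. The best surfaces are then the ones that follow the rules, and their
genus records the stored number.

Three more ingredients are borrowed. Rows that shrink from one level to the
next come from Kari's tiling of the hyperbolic plane \cite{Kari07}. Letting a
Turing machine in a second layer check the digits of a frequency is an idea of
Hochman and Meyerovitch \cite{HM}. Bounding a genus by assigning angles to
corners is classical, see \cite{Gersten,DH}.

\paragraph{}
Section \ref{sec:gluings} recalls how products of commutators give surfaces.
Section \ref{sec:tiles} builds the tiles and involves no group theory. In
section \ref{sec:group} we turn the tiles into a hyperbolic group, and in
section \ref{sec:scl} we compute $\scl(g)$. The theorem above and the
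undecidability results are derived in the last section.

\section{Commutators and Gluings}
\label{sec:gluings}

\subsection{Stable commutator length}

For $g\in[G,G]$, let $\cl(g)$ be the least number of commutators whose product
is $g$. For any $g\in G$, put
\[ \scl(g)=\inf\left\{ \cl(g^N)/N \;\middle|\; N\geq1,\ g^N\in[G,G]\right\}, \]
with $\inf\emptyset=\infty$. A \emph{homogeneous quasimorphism} is a map
$\phi:G\to\RR$ such that $\phi(g^n)=n\phi(g)$ for all $g\in G$ and $n\in\ZZ$,
and such that $D(\phi)=\sup_{g,h}|\phi(gh)-\phi(g)-\phi(h)|$ is finite.

\begin{fact}[\cite{Bavard}, {\cite[Chapter 2]{CalBook}}]
\label{fact:bavard}
Let $G$ be a finitely generated group. A homogeneous quasimorphism $\phi$ is
at most $2pD(\phi)$ in absolute value on a product of $p$ commutators.

If $|\phi(g)|\leq 2\rho D(\phi)$ for every homogeneous quasimorphism $\phi$,
homomorphisms included, then $\scl(g)\leq\rho$.
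\end{fact}

\subsection{Gluings}

Let $G=\langle S\mid R\rangle$ be a finite presentation with cyclically
reduced relators. A \emph{corner} of a relator is a position between two
cyclically consecutive letters $s,t$. We write it $st$, but it remembers its
relator and its position. The \emph{link} is the graph with vertex set
$S^{\pm1}$ that has one edge between $t$ and $s^{-1}$ for each corner $st$.

A \emph{cell} is an oriented polygon whose sides, read counterclockwise, spell
$r$ or $r^{-1}$ for some $r\in R$. Its sign $\sgn$ is $+1$ in the first case
and $-1$ in the second. We identify its corners with those of $r$.

\begin{defn}
A \emph{gluing} for a nonempty word $w$ is a closed connected oriented surface
made of finitely many cells and of one \emph{outer} polygon spelling $w^{-1}$,
in which every side labelled $s$ is paired with a side labelled $s^{-1}$.

It is \emph{reduced} if no two paired sides come from the same position of the
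same relator.
\end{defn}

Turning around a vertex of a gluing, we read pairs of letters
$s_1t_1,s_2t_2,\dots$ with $t_{i+1}=s_i^{-1}$. The corners of cells at this
vertex therefore trace a walk in the link, in which negative cells use their
edges backwards. In a reduced gluing this walk never backtracks.

\begin{fact}
\label{fact:gluing}
\leavevmode
\begin{enumerate}
\item If $w$ is a product of $p\geq0$ commutators in $G$, there is a reduced
  gluing for $w$ of genus at most $p$ \cite{Culler,Olshanskii}.
\item If $w$ has a gluing of genus $0$ with $m$ cells, then $w$ is freely
  equal to a product of $m$ conjugates of elements of $R^{\pm1}$ (van Kampen's
  lemma).
\item If no sphere can be glued from cells alone in a reduced way, the
  presentation complex is aspherical \cite{Gersten}.
\end{enumerate}
\end{fact}

We recall why the first item holds. Map a surface of genus $p$ with boundary
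$w$ to the presentation complex, transversely to the centres of the $2$-cells
and to the midpoints of the edges. The preimages form a system of discs and
arcs. If the number of discs is minimal, no arc joins two mirror discs, since
these could be cancelled. Cap the boundary by one more disc, and keep the
connected component of discs and arcs that contains it. This is a ribbon graph
of genus at most $p$, and its dual is the required gluing.

Suppose now that each corner $c$ of each polygon has a real \emph{angle}
$\angle c$, measured in full turns. The angle $\angle V$ of a vertex $V$ is the
sum of the angles of its corners. The \emph{area} of a polygon $P$ is
$\sum_{c\in P}(\frac12-\angle c)-1$. Counting vertices, edges and faces gives
the Gauss--Bonnet formula
\begin{equation}
\label{eq:GB}
-\chi=\sum_V(\angle V-1)+\sum_P\area(P).
\end{equation}
The corners of the outer polygon will always have angle $1/2$, so that its
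area is $-1$.

\section{A Variation on Kari's Tiles}
\label{sec:tiles}

The goal of this section is a finite set of tiles that stores a given real
number $x$. Each tile sits on top of $b$ smaller ones. Throughout the article,
\[ b=31,\qquad \beta=2^{13}. \]
It is essential that these constants do not depend on $x$.

\subsection{Definitions}

\begin{defn}
A real number $x$ is \emph{feasible} if some Turing machine, on input $n$,
returns an integer $A$ with $|2^nx-A|\leq1$, using time polynomial in $n$ and
space $O(n)$.
\end{defn}

Real algebraic numbers are feasible, by bisection. So are $\pi$ and $e$, by
summing the usual series with $O(n)$ bits of precision. The image of a
feasible number under a fractional linear map with integer coefficients is
feasible.

Fix a feasible $x\in[0,1]$. Let $A_0=0$, and for $n\geq1$ let $A_n$ be the
answer of the machine on input $13n$. Put $x_n=\beta^nx-A_n$ and
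$\epsilon_n=A_n-\beta A_{n-1}$. Then
\begin{equation}
\label{eq:orbit}
x_0=x,\qquad x_n=\beta x_{n-1}-\epsilon_n,\qquad |x_n|\leq1,\qquad
|\epsilon_n|\leq\beta+1 .
\end{equation}
Row $n$ of a tiling will store $x_n$, and so it has to know $\epsilon_n$. To
this end we group the rows into \emph{bands} $\{L,\dots,2L-1\}$, where $L$ is a
power of two, and run one machine in each band.

The tops of the bands are marked by a second affine system. Let $k_n=1$ if
$n+1$ is a power of two, and $k_n=0$ otherwise. For $y=(y',y'')\in\RR^2$ put
\[
\begin{array}{lcl}
f_0(y)=(2y',\,y''/4), &\quad& \ell_0(y)=1-2y',\\
f_1(y)=(y''/2,\,1), && \ell_1(y)=y'-1 .
\end{array}
\]
Define $y_0=(1,1)$ and $y_n=f_{k_n}(y_{n-1})$.

\begin{fact}
\label{fact:marks}
For all $n\geq1$ we have $y_{n-1}\in[0,1]^2$, $\ell_{k_n}(y_{n-1})\geq0$ and
$\ell_{1-k_n}(y_{n-1})\leq-1/2$.
\end{fact}

Indeed, by induction, $y_{L-1+j}=(2^{1-L+j},4^{-j})$ whenever $L$ is a power of
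two and $0\leq j\leq L-1$.

\subsection{Checking one band}

Let $\Sigma$ be a finite alphabet with a map
$\epsilon:\Sigma\to\{-\beta-1,\dots,\beta+1\}$. When $L$ is a power of two, we
call a word of $\Sigma^L$ \emph{correct} if its image under $\epsilon$ is
$\epsilon_{2L-1}\epsilon_{2L-2}\cdots\epsilon_L$. Given a finite automaton
$\mathcal A$ over $\Sigma\times\Sigma$, we write $w\to w'$ if $w$ and $w'$ have
the same length and $\mathcal A$ accepts the sequence of their pairs of
letters.

\begin{proposition}
\label{prop:checker}
We can choose $\Sigma$, $\epsilon$ and $\mathcal A$ so that, for every power of
two $L$:
\begin{itemize}
\item there is an infinite chain $w_0\to w_1\to\cdots$ of correct words of
  length $L$;
\item in any chain $w_0\to\cdots\to w_W$ of words of length $L$ with
  $W\geq2^{L+1}$, all words are correct.
\end{itemize}
\end{proposition}

\begin{proof}
As $x$ is feasible, there is a deterministic one-tape machine that decides
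whether a sequence of $L$ integers is $\epsilon_{2L-1}\cdots\epsilon_L$, in
time polynomial in $L$, using only these $L$ cells and a large work alphabet.
We let it idle once it has halted. Choose $L_0$ so that it halts in fewer than
$2^L$ steps when $L\geq L_0$.

A word over $\Sigma$ has three tracks: the values of $\epsilon$, which are
never modified, a binary counter, and a configuration of the machine. For
words of length $L\geq L_0$, a step $w\to w'$ increments the counter modulo
$2^L$ and does the following. If the counter of $w$ is not $2^L-1$, the machine
makes one move. If it is $2^L-1$, the machine is required to be in its
accepting state, and is reset to its initial configuration. For each power of
two $L<L_0$, the only step is $w\to w$ for one fixed correct word $w$. A finite
automaton recognises this relation.

Let $L\geq L_0$. Starting from correct values, a zero counter and the initial
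configuration gives an infinite chain. Conversely, any $2^{L+1}$ consecutive
steps include two resets. Between them the machine runs from its initial
configuration and accepts, so the words are correct.
\end{proof}

Let $\mathcal Q$ be the set of states of $\mathcal A$. We may suppose there is
a single initial state.

\subsection{The tiles}

The set of \emph{digits} is $\mathcal D=\{0,1\}^2\times\{-1,0,1\}$. The set of
\emph{carries} is
\[ \mathcal C=\tfrac1{4b}\ZZ^4\cap
   \big([-2,2]^2\times[-\beta,\beta]\times[-2,2]\big). \]
For $k\in\{0,1\}$ and $\epsilon\in\ZZ$, define an affine map from
$\RR^2\times\RR$ to $\RR^2\times\RR\times\RR$ by
\[ F_{k,\epsilon}(y,\xi)=\big(f_k(y),\ \beta\xi-\epsilon,\ \ell_k(y)\big). \]
A \emph{horizontal colour} is a pair $(d,\mu)$, where $d\in\mathcal D$ and
$\mu\in\mathcal Q\cup\{\bot\}$ is a \emph{message}. A \emph{vertical colour} is
a triple $(k,c,s)\in\{0,1\}\times\mathcal C\times\Sigma$.

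\begin{defn}
A \emph{base tile} has only a top colour $((1,1,\xi),\mu)$, where
$\xi\in\{0,1\}$ and $\mu$ is $\bot$ or an accepting state.

A \emph{row tile} has bottom colours $(d_1,\mu_1),\dots,(d_b,\mu_b)$, a top
colour $(d,\mu)$, a left colour $(k,c,s)$ and a right colour $(k,c',s')$. We
ask that $\epsilon(s)=\epsilon(s')$, call this number $\epsilon$, and impose
two rules.
\begin{itemize}
\item[(K)] $\displaystyle F_{k,\epsilon}\Big(\frac{d_1+\dots+d_b}{b}\Big)+c-c'
  \in\{d\}\times\NN$, where $\NN=\{0,1,2,\dots\}$.
\item[(M)] $\mu_1=\dots=\mu_{b-1}=\bot$, and one of the following holds:
  \begin{itemize}
  \item $k=0$, $\mu=\mu_b=\bot$ and $s=s'$;
  \item $k=0$, and $\mathcal A$ can go from $\mu$ to $\mu_b$ by reading
    $(s,s')$;
  \item $k=1$, $\mu$ is $\bot$ or an accepting state, and $\mathcal A$ can go
    from its initial state to $\mu_b$ by reading $(s,s')$.
  \end{itemize}
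\end{itemize}
\end{defn}

Rule (K) is Kari's equation, with one more coordinate that checks
$\ell_k\geq0$ on average. Rule (M) says that each tile at the top of a band
starts a run of $\mathcal A$, which travels down its right-hand side.

\begin{defn}
A \emph{block} of height $n$ and width $W$ is an array of tiles with rows
$0,\dots,n$. Row $m$ has $Wb^{n-m}$ tiles, which are base tiles if $m=0$ and
row tiles otherwise. For $m\geq1$, consecutive tiles of row $m$ agree on their
common vertical colour, and the bottom colours of row $m$, from left to right,
are the top colours of row $m-1$.
\end{defn}

\begin{proposition}
\label{prop:exists}
Let $n=2L-1$, with $L$ a power of two. There is a block of height $n$ and
width $1$ in which the numbers $\xi$ of the base tiles add up to
$\lfloor b^nx\rfloor$.
\end{proposition}

\begin{proof}
Let $z_m=(y_m,x_m)$. Give the $j$-th tile of row $m$ the top digit
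$\lfloor jz_m\rfloor-\lfloor (j-1)z_m\rfloor$, with floors taken
coordinatewise. It lies in $\mathcal D$. In row $0$ it has the form
$(1,1,\xi)$ with $\xi\in\{0,1\}$, and these $\xi$ add up to
$\lfloor b^nx\rfloor$.

In row $m\geq1$ take $k=k_m$. Write $z=z_{m-1}$ and $F=F_{k_m,\epsilon_m}$, and
let $B$ be the linear part of $F$. By (\ref{eq:orbit}) and Fact
\ref{fact:marks}, $F(z)\in\{z_m\}\times[0,\infty)$. To the right of the $j$-th
tile, put the carry
\[
c_j=\tfrac1bB\lfloor bjz\rfloor+jF(0)-\lfloor jF(z)\rfloor
   =\tfrac1bB\big(\lfloor bjz\rfloor-bjz\big)+jF(z)-\lfloor jF(z)\rfloor ,
\]
and put $c_0=0$ at the left end. The first expression shows that
$c_j\in\frac1{4b}\ZZ^4$, and the second then shows that $c_j\in\mathcal C$. The
left-hand side of (K) for the $j$-th tile is
$\lfloor jF(z)\rfloor-\lfloor(j-1)F(z)\rfloor$, so (K) holds.

Finally, in each band take an infinite chain $w_0\to w_1\to\cdots$ of correct
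words, written from top to bottom. Consider the \emph{slice} formed by the
$j$-th tile of the top row of the band and the tiles of the band below it. In
each row of the slice, all vertical sides carry the corresponding letter of
$w_{j-1}$, except the last one, which carries that of $w_j$. The last tiles of
these rows send downwards the states of an accepting run for
$w_{j-1}\to w_j$. All other messages are $\bot$. Then (M) holds.
\end{proof}

\begin{proposition}
\label{prop:forces}
Let $n=2L-1$, with $L$ a power of two. In a block of height $n$ and width
$W\geq2^{n+4}$, every tile of row $m$ has $\epsilon=\epsilon_m$, for
$L\leq m\leq n$.
\end{proposition}

\begin{proof}
All tiles of row $m\geq1$ have the same $k$, say $k'_m$. Let $\bar y_m$ be the
mean of the first two coordinates of the top digits of row $m$, so that
$\bar y_0=y_0$. Put $\delta=4/W$. Averaging (K) over row $m$, the inner
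carries cancel, and we get in the supremum norm
\[ |f_{k'_m}(\bar y_{m-1})-\bar y_m|\leq\delta,\qquad
   \ell_{k'_m}(\bar y_{m-1})\geq-\delta . \]
We claim that $k'_m=k_m$ and $|\bar y_m-y_m|\leq(2^m-1)\delta$ for
$1\leq m\leq n$. The maps $f_k$ and $\ell_k$ are $2$-Lipschitz. So the estimate
for $m-1$ gives $\ell_{k'_m}(y_{m-1})>-2^m\delta\geq-1/4$, whence $k'_m=k_m$ by
Fact \ref{fact:marks}. The estimate for $m$ follows.

Thus row $n$ is the only row of the band $\{L,\dots,n\}$ with $k=1$, and row
$L-1$ has $k=1$ or is the base row. Cut the band into its $W$ slices. By (M)
and downward induction, in each row of a slice the last tile performs a
transition of $\mathcal A$ and the other tiles have $s=s'$. These transitions
form a run from the initial state. Its last state is the top message of a tile
of row $L-1$, so it is accepting.

The words of $\Sigma^L$ read on the boundaries of the slices therefore form a
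chain $w_0\to\cdots\to w_W$. As $W\geq2^{L+1}$, they are correct by
Proposition \ref{prop:checker}.
\end{proof}

\section{From Tiles to Groups}
\label{sec:group}

\subsection{The presentation}

Besides $x$, fix integers $K_0,K_1\geq3$ and $M_0,M_1\geq1$. A base tile with
digit $\xi$ will account for $M_\xi$ copies of $g$ and $K_\xi$ commutators.

Two tiles may agree along their whole bottom side, which would spoil
hyperbolicity. We prevent this by padding the horizontal colours. Let $q$ be
the number of pairs $(\tau,j)$, with $\tau$ a row tile and $1\leq j\leq b$. Fix
a bijection $\theta$ from these pairs to $\ZZ/q\ZZ$.

\begin{defn}
The group $G$ has the following generators: a letter $g$; \emph{horizontal}
letters $h(i,a,u)$, for $1\leq i\leq b$, $a$ a horizontal colour and
$u\in\ZZ/q\ZZ$; \emph{vertical} letters $v_0$ and $v(e)$, for $e$ a vertical
colour; and the \emph{private} letters introduced below.

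Let $1\leq j\leq b$ and $u\in\ZZ/q\ZZ$. For each row tile $\tau$, with bottom
colours $a_1,\dots,a_b$, top colour $a$, left colour $e$ and right colour $e'$,
there is a \emph{row relator}
\[ h(1,a_1,u+\theta)\,h(2,a_2,u+2\theta)\cdots h(b,a_b,u+b\theta)\cdot
   v(e')\cdot h(j,a,u)^{-1}\cdot v(e)^{-1}, \]
where $\theta=\theta(\tau,j)$. For each base tile, with top colour
$a=((1,1,\xi),\mu)$, there is a \emph{base relator}
\[ g^{M_\xi}\,\omega\cdot v_0\cdot h(j,a,u)^{-1}\cdot v_0^{-1}. \]
Here $\omega=\prod_{i=1}^{K_\xi}z_iz_i'z_i^{-1}z_i'^{-1}$, where the $z_i,z'_i$
are distinct private letters that occur in no other relator.
\end{defn}

The four factors separated by dots are the \emph{bottom}, \emph{right},
\emph{top} and \emph{left} of the relator. The padding has the following
effect.

\begin{fact}
\label{fact:padding}
Two consecutive bottom letters of a row relator determine this relator and
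their position in it.
\end{fact}

Indeed they give the position $i$, and also $u+i\theta$ and $u+(i+1)\theta$,
hence $\theta$ and $u$.

\subsection{Angles}

Assign to each letter a direction $\varphi\in\RR/\ZZ$ as follows, where $h$ is
any horizontal letter and $z$ any private letter:
\[
\begin{array}{c|cccc|ccc}
s & h & v(e) & h^{-1} & v(e)^{-1},\ v_0^{-1} & g & v_0 & g^{-1},\ z^{\pm1}\\
\hline
\varphi(s) & 0 & 1/6 & 1/3 & 2/3 & 0 & 1/4 & 1/2
\end{array}
\]
The angle of a corner $st$ is the representative of
$\varphi(s^{-1})-\varphi(t)$ in $[0,1)$. Call a corner \emph{lateral} if it is
adjacent to a vertical letter. Each relator has four lateral corners.
Explicitly:
\begin{itemize}
\item In a row relator, the two lower lateral corners have angle $1/6$, and
  the other $b+1$ corners have angle $1/3$. The area is $(b-1)/6=5$.
\item In a base relator, the two upper lateral corners have angle $1/3$ and
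  the two lower ones have angle $1/4$. The corners $gg$ have angle $1/2$, and
  the remaining $4K_\xi$ corners have angle $0$. The area is
  $2K_\xi-1/6\geq5$.
\end{itemize}
The corners of angle $0$ of a base relator form in the link the path
\[ g^{-1},\ z_1,\ z_1'^{-1},\ z_1^{-1},\ z_1',\ z_2,\ \dots,\ z'_{K_\xi} . \]
So the corners of angle $0$ of all relators together form a tree.

\begin{proposition}
\label{prop:vertex}
Let $V$ be a vertex of a reduced gluing. Suppose that $V$ is not on the outer
polygon, or that this polygon spells $g^{-N}$ with $N\geq1$.
\begin{enumerate}
\item If no negative cell has a corner at $V$, then $\angle V$ is a positive
  integer.
\item If no negative cell has a lateral corner at $V$, then $\angle V\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s_1t_1,s_2t_2,\dots$ be the pairs of letters read around $V$. In case 1,
each angle is congruent to $\varphi(s_i^{-1})-\varphi(t_i)$ modulo $1$; this
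includes the outer corners $g^{-1}g^{-1}$. As $t_{i+1}=s_i^{-1}$, the sum
telescopes, and $\angle V$ is an integer. It is not zero, because a tree has no
closed walk without backtracking.

In case 2, suppose first that $V$ has a corner between the bottom sides $i$
and $i+1$ of a row cell, of either sign. The corresponding edge of the link
joins a letter $h(i+1,\cdot,\cdot)$ to a letter $h(i,\cdot,\cdot)^{-1}$, with
$1\leq i<b$. All edges at these two vertices of the link have angle $1/3$,
since lower lateral corners of row relators only involve $h(1,\cdot,\cdot)$ and
$h(b,\cdot,\cdot)^{-1}$. The link has no loops, and by Fact \ref{fact:padding}
no other edge joins the same two vertices. So the walk around $V$ has length at
least $3$, and $\angle V\geq1$.

Otherwise, each corner of a negative cell at $V$ is a non-lateral corner of a
base cell. Its angle is $0$ or $1/2$, hence congruent to its own opposite, and
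the argument of case 1 applies.
\end{proof}

\subsection{Hyperbolicity}

\begin{proposition}
\label{prop:hyp}
The group $G$ is hyperbolic and torsion-free, and its presentation is
aspherical. If $4K_\xi>5M_\xi+15$ for $\xi=0,1$, the presentation is
$C'(1/6)$.
\end{proposition}

\begin{proof}
Let $w$ be a nonempty word that is trivial in $G$. Take a reduced gluing for
$w$ of genus $0$, with $m$ cells. At most $|w|$ vertices lie on the outer
polygon. By Proposition \ref{prop:vertex}, at most $4m$ other vertices have
angle less than $1$. All angles are nonnegative, so (\ref{eq:GB}) gives
\[ -2\geq-|w|-4m+5m-1 . \]
Hence $m\leq|w|$. By Fact \ref{fact:gluing} the Dehn function is linear, so $G$
is hyperbolic \cite[III.H.2]{BH}.

For a reduced sphere made of $m$ cells alone, the same count gives $-2\geq m$.
So there is no such sphere. The presentation complex is therefore aspherical,
and $G$ is torsion-free.

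By Fact \ref{fact:padding}, a piece of a row relator does not contain two
consecutive bottom letters. Its length is thus at most $5$, which is less than
$(b+3)/6$. The link has no multiple edge at a private letter, so a piece of
length at least $2$ contains no private letter. A piece of a base relator has
therefore length at most $M_\xi+3$, while the relator has length
$M_\xi+4K_\xi+3$. The last claim follows.
\end{proof}

\section{Computing the Stable Commutator Length}
\label{sec:scl}

This section proves the following.

\begin{theorem}
\label{thm:main}
Let $x\in[0,1]$ be feasible, and let $G$ be the group of section
\ref{sec:group}. Suppose that real numbers $\rho>0$ and $\eta$ satisfy
$|\eta|\leq10^{-7}$ and
\begin{equation}
\label{eq:eta}
K_\xi-\rho M_\xi=\eta\,(\xi-x)\qquad\text{for }\xi=0,1 .
\end{equation}
Then $\scl(g)=\rho$.
\end{theorem}

Informally, $\rho$ is the number of commutators per copy of $g$ when the base
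digits have mean $x$, and $|\eta|$ is the genus saved by cheating on one digit.

\subsection{The upper bound}

\begin{proposition}
\label{prop:upper}
$\scl(g)\leq\rho$.
\end{proposition}

\begin{proof}
Take the block of height $n$ given by Proposition \ref{prop:exists}. We turn
its tiles into relators from the top down. For the top tile, use any pair
$(j,u)$. If a tile has become a relator whose $i$-th bottom letter is
$h(i,a,u')$, use the pair $(i,u')$ for the $i$-th tile below it.

Each relator says that its bottom equals $vhv'^{-1}$, where $v$, $h$ and $v'$
are its left, top and right letters. Along a row the vertical letters cancel.
So, if $\xi_1,\dots,\xi_{b^n}$ are the base digits,
\[ \prod_{j=1}^{b^n} g^{M_{\xi_j}}\omega_j=w \quad\text{in $G$,} \]
for a word $w$ of length $2n+3$. Put $N=\sum_jM_{\xi_j}\geq b^n$ and
$K=\sum_jK_{\xi_j}$. Moving the $\omega_j$ aside by conjugation, we see that
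$g^N$ is $w$ times a product of $K$ commutators. By (\ref{eq:eta}),
$K-\rho N=\eta(\lfloor b^nx\rfloor-b^nx)\leq1$.

Let $\phi$ be a homogeneous quasimorphism, and let $\Phi$ be the maximum of
$|\phi|$ on the generators. Then
\[ N|\phi(g)|\leq(2n+3)(\Phi+D(\phi))+D(\phi)+2(\rho N+1)D(\phi). \]
Dividing by $N$ and letting $n$ grow gives $|\phi(g)|\leq2\rho D(\phi)$. We
conclude by Fact \ref{fact:bavard}.
\end{proof}

\subsection{The cost of defects}

From now on, $g^N$ is a product of $p$ commutators, with $N\geq1$. We fix a
reduced gluing for $g^N$ of genus at most $p$. Our aim is to show that
$p\geq\rho N$.

No edge of the link joins the letters $h^{\pm1},v(e)^{\pm1},v_0^{-1}$ to the
other letters. Call a vertex of the gluing \emph{upper} if its walk visits
letters of this first kind. The corners at upper vertices are the corners of
row cells and the two top corners of base cells. They all have angle at least
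$1/6$.

\begin{defn}
An upper vertex is \emph{standard} if it has angle $1$ and touches only
positive cells. A cell is \emph{good} if it is positive and all its upper
vertices are standard. We write $\Delta$ for the number of cells that are not
good.
\end{defn}

Around a standard vertex the directions $\varphi$ make exactly one turn. They
are either $0,\frac13,\frac23$ or $0,\frac16,\frac13,\frac23$. These are the
two configurations of Figure \ref{fig:standard}.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[scale=1.4]
\draw (0,0) rectangle (6,1.6);
\draw (0,0.8)--(6,0.8);
\draw (3,0.8)--(3,1.6);
\foreach \x in {1,...,5} \draw (\x,0)--(\x,0.8);
\fill (1,0.8) circle (1.5pt);
\fill (3,0.8) circle (1.5pt);
\node at (1,1.03) {$\frac13$};
\node at (0.83,0.57) {$\frac13$};
\node at (1.17,0.57) {$\frac13$};
\node at (2.83,1.03) {$\frac16$};
\node at (3.17,1.03) {$\frac16$};
\node at (2.83,0.57) {$\frac13$};
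\node at (3.17,0.57) {$\frac13$};
\end{tikzpicture}
\caption{The two kinds of standard vertices, drawn with $b=3$.}
\label{fig:standard}
\end{figure}

\begin{proposition}
\label{prop:cost}
Let $\xi(P)$ be the digit of the base cell $P$. Then
\[ N=\sum_{P\ \mathrm{base}}\sgn(P)\,M_{\xi(P)}
   \qquad\text{and}\qquad
   p\geq\sum_{P\ \mathrm{base}}\sgn(P)\,K_{\xi(P)}+\frac{\Delta}{70} . \]
\end{proposition}

\begin{proof}
Sides are paired with sides carrying the inverse letter, so every letter has
total exponent zero in the gluing. For the letter $g$, this is the first
formula. For the horizontal letters, it gives
\[ (b-1)\sum_{P\ \mathrm{row}}\sgn(P)=\sum_{P\ \mathrm{base}}\sgn(P). \]
Let $K=\sum_{P\ \mathrm{base}}\sgn(P)K_{\xi(P)}$. A row cell has area $(b-1)/6$
and a base cell has area $2K_\xi-1/6$. Hence the sum of $\sgn(P)\area(P)$ over
all cells is $2K$. If there are $\nu$ negative cells, the total area of the
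cells is then at least $2K+10\nu$.

Let $X=\sum_V\max(\angle V-1,0)$. By Proposition \ref{prop:vertex}, at most
$4\nu$ vertices have angle less than $1$. So (\ref{eq:GB}) gives
$2p-2\geq X-4\nu+2K+10\nu-1$, and in particular
\[ 2p\geq2K+X+6\nu . \]

It remains to bound $\Delta$. An upper vertex $V$ has at most $6\angle V$
corners. If it is not standard and touches no negative cell, then
$\angle V\geq2$ by Proposition \ref{prop:vertex}, so it has at most
$12(\angle V-1)$ corners. At most $(b+3)\nu=34\nu$ upper vertices touch a
negative cell, and each of them has at most $6\max(\angle V-1,0)+6$ corners. A
cell that is not good is negative or has one of the corners just counted.
Therefore $\Delta\leq\nu+12X+204\nu\leq35(X+6\nu)$.
\end{proof}

\subsection{The effect of defects}

We now look for blocks inside the gluing. The next fact is read off Figure
\ref{fig:standard}.

\begin{fact}
\label{fact:neighbours}
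Let $P$ be a good cell. The cell across its top side is a positive row cell,
the \emph{parent} of $P$. The cell $P^+$ across its right side is positive, and
is a base cell exactly when $P$ is.

If $P$ is a row cell, the cells $P_1,\dots,P_b$ across its bottom sides are
positive. We call them its \emph{children}. For $i<b$, the cell $P_{i+1}$ is
glued to the right of $P_i$. The cell across the first bottom side of $P^+$ is
glued to the right of $P_b$.
\end{fact}

\begin{defn}
Let $T_0$ be the set of good base cells. For $n\geq1$, let $T_n$ be the set of
good row cells all of whose children are in $T_{n-1}$.

A cell of $T_{n-1}$ is an \emph{orphan} if its parent is not in $T_n$.
\end{defn}

We have $b|T_n|\leq|T_{n-1}|$, so $T_n$ is empty for large $n$. The map
$P\mapsto P^+$ is injective, so it splits $T_n$ into cycles and maximal paths.
By Fact \ref{fact:neighbours}, $W$ consecutive cells of such a cycle or path,
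together with their descendants, spell a block of height $n$ and width $W$. On
a cycle we may turn several times, so $W$ can be as large as we like.

\begin{proposition}
\label{prop:count}
\leavevmode
\begin{enumerate}
\item For $n\geq0$, the set $T_n$ has at most $(n+1)\Delta$ maximal paths.
\item For $n\geq1$, the set $T_{n-1}$ has at most $b(2n+1)\Delta$ orphans.
\item For $m\geq1$, at most $m(4b)^m\Delta$ cells of $T_m$ have
  $\epsilon\neq\epsilon_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Let $P$ be the last cell of a maximal path of $T_n$. There are at most
$\Delta$ such cells for which $P^+$ is not good, and this settles the case
$n=0$. Suppose that $n\geq1$ and that $P^+$ is good. Then some child of $P^+$
is not in $T_{n-1}$. The first such child is glued to the right of a cell $Q$
of $T_{n-1}$, which is the last cell of a maximal path. As $Q$ determines $P^+$
and hence $P$, induction gives at most $n\Delta$ cells $P$ of this second kind.

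2. The parent of an orphan is either not good, or it is good and has children
both inside and outside $T_{n-1}$. In the second case one of its children is
the first or last cell of a maximal path of $T_{n-1}$. So there are at most
$\Delta+2n\Delta$ such parents, and each has at most $b$ orphans below it.

3. Let $n$ be the top of the band containing $m$, so that $m\leq n\leq2m-1$.
Starting from a cell of $T_m$ and following parents, we either meet an orphan
in $T_{j-1}$, for some $m<j\leq n$, or reach $T_n$. The number of cells of the
first kind is at most
\[ \sum_{m<j\leq n}b(2j+1)\Delta\cdot b^{j-1-m}\leq8m\,b^{m-1}\Delta . \]
By Proposition \ref{prop:forces}, a cell of the second kind has
$\epsilon=\epsilon_m$ unless it lies below a maximal path of $T_n$ with fewer
than $2^{n+4}$ cells. The number of these exceptions is at most
\[ (n+1)\Delta\cdot2^{n+4}\cdot b^{n-m}\leq16m\,4^mb^{m-1}\Delta . \]
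The total is at most $24m\,4^mb^{m-1}\Delta\leq m(4b)^m\Delta$.
\end{proof}

The number of errors may thus grow exponentially with the height. However, an
error in row $m$ is damped by a factor $(b/\beta)^m$ on its way down, and
$\beta$ was chosen large enough to win.

\begin{proposition}
\label{prop:robust}
$\displaystyle\Big|\sum_{P\ \mathrm{base}}\sgn(P)\,(\xi(P)-x)\Big|
 \leq10^5\Delta$.
\end{proposition}

\begin{proof}
For any cell $P$, let $\xi(P)$ be the third coordinate of its top digit. For a
row cell, let $\epsilon(P)$ be its number $\epsilon$, and let $c(P)$ and
$c'(P)$ be the third coordinates of its left and right carries. Put
\[ E_m=\sum_{P\in T_m}(\xi(P)-x_m). \]
Let $m\geq1$ and $P\in T_m$. Subtracting (\ref{eq:orbit}) from the third
coordinate of (K) gives
\[ \frac\beta b\sum_{i=1}^b\big(\xi(P_i)-x_{m-1}\big)
   =\big(\xi(P)-x_m\big)+\big(\epsilon(P)-\epsilon_m\big)+\big(c'(P)-c(P)\big).
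\]
We sum this over $T_m$. On the left we obtain $\frac\beta bE_{m-1}$, except for
the terms of the orphans, each of which is at most $2\beta/b$ in absolute
value. On the right, the carries cancel along cycles and leave at most $2\beta$
for each maximal path, and $|\epsilon(P)-\epsilon_m|\leq3\beta$. Proposition
\ref{prop:count} now gives
\begin{align*}
\frac\beta b|E_{m-1}|
 &\leq|E_m|+\beta\big(2(2m+1)+2(m+1)+3m(4b)^m\big)\Delta\\
 &\leq|E_m|+4\beta m(4b)^m\Delta .
\end{align*}
That is, $|E_{m-1}|\leq\frac b\beta|E_m|+m(4b)^{m+1}\Delta$. Since $E_m=0$ for
large $m$ and $4b^2/\beta<1/2$,
\[ |E_0|\leq16b^2\Delta\sum_{m\geq1}m\Big(\frac{4b^2}{\beta}\Big)^{m-1}
   \leq64b^2\Delta . \]
The base cells outside $T_0$ are not good, and contribute at most $1$ each to
the sum in the statement. This sum is therefore at most
$(64b^2+1)\Delta=61505\Delta$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
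By Proposition \ref{prop:cost}, equation (\ref{eq:eta}) and Proposition
\ref{prop:robust},
\[ p-\rho N\geq\frac\Delta{70}+\eta\sum_{P\ \mathrm{base}}\sgn(P)(\xi(P)-x)
   \geq\frac\Delta{70}-\frac\Delta{100}\geq0 . \]
Hence $\scl(g)\geq\rho$. Proposition \ref{prop:upper} is the reverse
inequality.
\end{proof}

\section{Applications}

\subsection{Values}

\begin{theorem}
\label{thm:values}
Every feasible number $\rho>0$ is the stable commutator length of a generator
of a torsion-free hyperbolic group with a finite aspherical presentation. If
$\rho\geq2$, the presentation can be taken to be $C'(1/6)$.
\end{theorem}

\begin{proof}
If $\rho$ is rational, write $\rho=K_0/M_0$ with $K_0\geq3$ and $M_0\geq7$. Take
$K_1=K_0$, $M_1=M_0$ and $x=\eta=0$.

If $\rho$ is irrational, take two consecutive convergents
$K_0/M_0<\rho<K_1/M_1$ of its continued fraction, with $K_\xi\geq3$ and
$M_\xi\geq10^8$. Then $|K_\xi-\rho M_\xi|<10^{-8}$. Put
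\[ \eta=(K_1-\rho M_1)-(K_0-\rho M_0),\qquad x=\frac{\rho M_0-K_0}{\eta}. \]
We have $0<\eta<10^{-7}$ and $x\in[0,1]$. The number $x$ is feasible, being the
image of $\rho$ under a fractional linear map with integer coefficients.

In both cases (\ref{eq:eta}) holds, so Theorem \ref{thm:main} and Proposition
\ref{prop:hyp} apply. If $\rho\geq2$, then $K_\xi\geq2M_\xi-1$ and $M_\xi\geq7$,
so that $4K_\xi>5M_\xi+15$.
\end{proof}

\begin{cor}
There is a hyperbolic group, linear over $\ZZ$, with an element of stable
commutator length $\pi$. The same holds for every real algebraic number
$\rho\geq2$.
\end{cor}

\begin{proof}
A group with a finite $C'(1/6)$ presentation acts properly and cocompactly on a
CAT(0) cube complex \cite{Wise}. Being hyperbolic, it is then virtually
special, and in particular linear over $\ZZ$ \cite{Agol}.
\end{proof}

\subsection{Undecidability}

\begin{theorem}
Given a finite $C'(1/6)$ presentation and a generator $g$, it is undecidable
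whether $\scl(g)=2+10^{-7}$. It is also undecidable whether $\scl(g)$ is
rational.
\end{theorem}

\begin{proof}
Take $M_\xi=10^7+\xi$ and $K_\xi=2M_\xi+1$. For any $x\in[0,1]$, equation
(\ref{eq:eta}) holds with
\[ \rho=2+\frac1{10^7+x},\qquad \eta=-\frac1{10^7+x} . \]
So for feasible $x$ the presentation is $C'(1/6)$ and $\scl(g)=\rho$. The
presentation can be computed from a machine for $x$ together with explicit
bounds on its time and space, as these give the threshold $L_0$ of Proposition
\ref{prop:checker}.

Now let $\mathcal M$ be a Turing machine, started on the empty tape. For the
first claim, let $x=2^{-t}$ if $\mathcal M$ halts at step $t$, and $x=0$ if it
never halts. For the second, let $x$ be the sum of $2^{-t^2}$ over all $t\geq1$
such that $\mathcal M$ is still running after $t$ steps. Either number is
determined to within $2^{-n}$ by $n$ steps of $\mathcal M$. It is therefore
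feasible, with bounds computable from $\mathcal M$.

In the first case $\scl(g)=2+10^{-7}$ exactly when $\mathcal M$ never halts. In
the second case the binary expansion of $x$ is eventually periodic, and
$\scl(g)$ is rational, exactly when $\mathcal M$ halts.
\end{proof}

\section*{Open Problems}

Theorem \ref{thm:values} does not determine all the values of scl on
hyperbolic groups. They are right-computable \cite{Heuer}, and every value
obtained here is computable. Is scl always computable on a hyperbolic group?

Our presentations have a very large number of relators, and the method says
nothing about surface groups, $3$-manifold groups or one-relator groups.

Finally, our nearly optimal surfaces use the tiles with frequencies that are
in general irrational, so they do not single out a rational homology class. Can
an integral class in the second homology of a hyperbolic group have an
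irrational Gromov norm?

\begin{thebibliography}{Cal09b}

\bibitem[Ago13]{Agol}
Ian Agol.
\newblock The virtual Haken conjecture. With an appendix by I.~Agol, D.~Groves
  and J.~Manning.
\newblock {\em Documenta Mathematica}, 18:1045--1087, 2013.

\bibitem[Bav91]{Bavard}
Christophe Bavard.
\newblock Longueur stable des commutateurs.
\newblock {\em L'Enseignement Math\'ematique}, 37:109--150, 1991.

\bibitem[BH99]{BH}
Martin~R. Bridson and Andr\'e Haefliger.
\newblock {\em Metric Spaces of Non-Positive Curvature}.
\newblock Springer, 1999.

\bibitem[Cal09a]{CalBook}
Danny Calegari.
\newblock {\em scl}, volume~20 of {\em MSJ Memoirs}.
\newblock Mathematical Society of Japan, 2009.

\bibitem[Cal09b]{CalFree}
Danny Calegari.
\newblock Stable commutator length is rational in free groups.
\newblock {\em Journal of the American Mathematical Society}, 22:941--961,
  2009.

\bibitem[CF10]{CalFuj}
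Danny Calegari and Koji Fujiwara.
\newblock Stable commutator length in word-hyperbolic groups.
\newblock {\em Groups, Geometry, and Dynamics}, 4:59--90, 2010.

\bibitem[Che20]{Chen}
Lvzhou Chen.
\newblock Scl in graphs of groups.
\newblock {\em Inventiones Mathematicae}, 221:329--396, 2020.

\bibitem[Cul81]{Culler}
Marc Culler.
\newblock Using surfaces to solve equations in free groups.
\newblock {\em Topology}, 20:133--145, 1981.

\bibitem[DH91]{DH}
Andrew~J. Duncan and James Howie.
\newblock The genus problem for one-relator products of locally indicable
  groups.
\newblock {\em Mathematische Zeitschrift}, 208:225--237, 1991.

\bibitem[FFL23]{FFL}
Francesco Fournier-Facio and Yash Lodha.
\newblock Algebraic irrational stable commutator length in finitely presented
  simple groups.
\newblock {\em Groups, Geometry, and Dynamics}, 17, 2023.

\bibitem[Ger87]{Gersten}
Stephen~M. Gersten.
\newblock Reducible diagrams and equations over groups.
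\newblock In {\em Essays in Group Theory}, pages 15--73. Springer, 1987.

\bibitem[Gro93]{Gromov}
Mikhael Gromov.
\newblock Asymptotic invariants of infinite groups.
\newblock In {\em Geometric Group Theory, Vol.~2}, volume 182 of {\em London
  Mathematical Society Lecture Note Series}. Cambridge University Press, 1993.

\bibitem[Heu19]{Heuer}
Nicolaus Heuer.
\newblock The full spectrum of scl on recursively presented groups.
\newblock arXiv:1909.01309, 2019.

\bibitem[HM10]{HM}
Michael Hochman and Tom Meyerovitch.
\newblock A characterization of the entropies of multidimensional shifts of
  finite type.
\newblock {\em Annals of Mathematics}, 171:2011--2038, 2010.

\bibitem[Jea15]{Jeandel}
Emmanuel Jeandel.
\newblock Aperiodic subshifts of finite type on groups.
\newblock arXiv:1501.06831, 2015.

\bibitem[Kar96]{Kari96}
Jarkko Kari.
\newblock A small aperiodic set of Wang tiles.
\newblock {\em Discrete Mathematics}, 160:259--264, 1996.

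\bibitem[Kar07]{Kari07}
Jarkko Kari.
\newblock The tiling problem revisited.
\newblock In {\em Machines, Computations, and Universality}, volume 4664 of
  {\em Lecture Notes in Computer Science}, pages 72--79, 2007.

\bibitem[Ol'89]{Olshanskii}
A.~Yu. Ol'shanskii.
\newblock Diagrams of homomorphisms of surface groups.
\newblock {\em Siberian Mathematical Journal}, 30:961--979, 1989.

\bibitem[Wis04]{Wise}
Daniel~T. Wise.
\newblock Cubulating small cancellation groups.
\newblock {\em Geometric and Functional Analysis}, 14:150--214, 2004.

\bibitem[Zhu08]{Zhuang}
Dongping Zhuang.
\newblock Irrational stable commutator length in finitely presented groups.
\newblock {\em Journal of Modern Dynamics}, 2:499--507, 2008.

\end{thebibliography}

\end{document}
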